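\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\K}{\mathbb K}
\newcommand{\mc}{\widehat\mu}
\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cF}{\mathcal F}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\dist}{dist}

\title[Furstenberg's conjecture for measures with summable correlations]{Fourier coefficients, summable correlations and Furstenberg's $\times p$-$\times q$ conjecture without entropy}
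\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Furstenberg's $\times p$-$\times q$ conjecture for measures with summable correlations, with no assumption on their entropy. If $p$ and $q$ are coprime, Lebesgue measure is the only continuous $\times p$- and $\times q$-invariant probability measure $\mu$ on the circle such that
\[
\sum_{n\ge 0}\Bigl|\,\mc\bigl(m(q^n-1)\bigr)-|\mc(m)|^2\Bigr|<+\infty\quad\text{for every }m\in\Z .
\]
It is enough that the ergodic sums of characters under $\times q$ have variance $O(N)$. We obtain analogous results for arbitrary multiplicatively independent integers and for commuting toral automorphisms. We also show, with no further hypothesis, that every continuous $\times p$- and $\times q$-invariant measure has positive upper R\'enyi dimension of every order $s<1/3$.
\end{abstract}

\maketitle

\section{Introduction}

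Let $\T=\R/\Z$. We write $\Leb$ for its Lebesgue measure, $\|x\|$ for the distance from $x\in\T$ to $0$, and $e(x)=e^{2i\pi x}$. The set of Borel probability measures on $\T$ is denoted by $\cP(\T)$, and the subset of \emph{continuous} ones (those without atoms) by $\cP_c(\T)$. The Fourier coefficients of $\mu\in\cP(\T)$ are
\[
\mc(n)=\int_\T e(nx)\,d\mu(x),\qquad n\in\Z .
\]
For an integer $q\ge2$, let $T_q$ be the map $x\mapsto qx$ of $\T$.

\subsection*{Furstenberg's conjecture and entropy}
Let $p,q\ge 2$ be multiplicatively independent. Furstenberg proved in \cite{F} that a proper closed subset of $\T$ invariant under $T_p$ and $T_q$ is finite. The corresponding statement for measures is open.

\medskip
\noindent Furstenberg's Conjecture: \emph{a measure $\mu\in\cP_c(\T)$ which is $T_p$- and $T_q$-invariant is equal to $\Leb$.}
\medskip

The first partial result is due to Lyons \cite{L}, who assumed that $p$ and $q$ are coprime and that one of the two maps is exact for $\mu$. Rudolph \cite{R} replaced exactness by ergodicity and positive entropy, and Johnson \cite{J} removed coprimality. Other proofs and extensions are in \cite{Host}, \cite{KS}, \cite{EL} and \cite{BLMV}. All of them rest on positive entropy. So does the theorem of Einsiedler and Fish \cite{EF}, where the semigroup is so large that positive entropy comes for free.

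Two recent works deal with entropy zero. Hochman \cite{Ho} shows that typical points of a continuous ergodic $T_p$-invariant measure have dense $T_q$-orbits. Burton and Juschenko \cite{BJ2} bound the entropy at finite resolution of certain hypothetical counterexamples. Neither identifies the measure, and Hochman points out that nothing is known about the conjecture itself in entropy zero.

\subsection*{Fourier coefficients and correlations}
Lyons proposed in \cite{L} to approach the problem through Fourier coefficients. His Conjecture (C4), which would imply Furstenberg's, predicts that $\inf_{k,k'\ge0}|\mc(p^kq^{k'})|=0$ for every $\mu\in\cP_c(\T)$. Badea and Grivaux disproved it in \cite{BG1}. They showed later in \cite{BG2} that $\mc(q^n)$ need not tend to $0$ even if $\mu$ is continuous and $T_p$-invariant. The conclusion of (C4) does hold under an entropy assumption \cite{BJ1}.

This leaves open which properties of $\mc$ can take the place of entropy. We show that a condition on two-point correlations is enough. If $\mu$ is $T_q$-invariant, the correlations of the character $x\mapsto e(mx)$ are
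\[
c_m(n)=\mc\bigl(m(q^n-1)\bigr)-|\mc(m)|^2,\qquad n\ge0 ,
\]
and the variance of its ergodic sums is
\[
V_m(N)=\int_\T\Bigl|\sum_{n=0}^{N-1}\bigl(e(mq^nx)-\mc(m)\bigr)\Bigr|^2d\mu(x)\le 2N\sum_{n=0}^{N-1}|c_m(n)| .
\]
Our main result says that in a counterexample to Furstenberg's conjecture, with $p$ and $q$ coprime, one of these variances must grow faster than it would for independent random variables.

We do not prove the conjecture in full. Nor do we answer the two questions of \cite{BG1}, whether $\{2^k3^{k'}\,;\,k,k'\ge0\}$ is a Kazhdan set and whether it is a rigidity sequence.

\section{Main results}\label{sec:main}

\begin{theorem}\label{ThVar}
Let $p,q\ge2$ be coprime, and let $\mu\in\cP_c(\T)$ be $T_p$- and $T_q$-invariant. Suppose that for every $m\in\Z$ there exists $\gamma<1/2$ such that
\[
V_m(N)=O\bigl(N(\log N)^{\gamma}\bigr)\quad\text{as }N\to+\infty .
\]
Then $\mu=\Leb$. This applies in particular if $\sum_{n\ge0}|c_m(n)|<+\infty$ for every $m\in\Z$.
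\end{theorem}

Lebesgue measure has $V_m(N)=N$ for $m\ne0$, so the condition characterizes it. The hypothesis involves the single map $T_q$, and it depends only on the spectral measures of the characters near the frequency $0$. It holds if these have bounded densities there, or if $T_q$ mixes characters at a rate $n^{-1-\eps}$.

Theorem \ref{ThVar} comes from a statement on deviations in the ergodic theorem. Set
\[
A_Nf(x)=\frac1N\sum_{n=0}^{N-1}f(q^nx).
\]

\begin{theorem}\label{ThDev}
Let $p,q\ge2$ be coprime, and let $\mu\in\cP_c(\T)$ be $T_p$- and $T_q$-invariant. Suppose that for every continuous $f:\T\to\R$ and every $\eps>0$ there exists $\beta<3/2$ such that
\begin{equation}\label{eq:dev}
\sum_{N\ge2}\frac{1}{(\log N)^{\beta}}\;\mu\Bigl(\Bigl|A_Nf-\int_\T f\,d\mu\Bigr|>\eps\Bigr)<+\infty .
\end{equation}
Then $\mu=\Leb$.
\end{theorem}

These hypotheses on $T_q$ do not force positive entropy. Condition \eqref{eq:dev} even holds for some continuous $T_q$-invariant measures with zero entropy and full support (Example \ref{ex}), to which neither Rudolph's theorem nor Furstenberg's topological theorem would apply. As far as we know, no earlier case of the conjecture allows such measures.

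\subsection*{Several multipliers and toral automorphisms}
Coprimality can be dropped if we use the correlations of the whole action. The condition then gets weaker as the rank grows. Given integers $p_1,\dots,p_r$ and $n\in\Z^r$, write
\[
p^{n^+}=\prod_i p_i^{\max(n_i,0)},\qquad p^{n^-}=\prod_i p_i^{\max(-n_i,0)} .
\]

\begin{theorem}\label{ThRank}
Let $r\ge2$, let $p_1,\dots,p_r\ge2$ be multiplicatively independent integers, and let $\mu\in\cP_c(\T)$ be invariant under $T_{p_1},\dots,T_{p_r}$. If
\[
\sum_{n\in\Z^r}\Bigl|\,\mc\bigl(m(p^{n^+}-p^{n^-})\bigr)-|\mc(m)|^2\Bigr|^{r-1}<+\infty\quad\text{for every }m\in\Z,
\]
then $\mu=\Leb$.
\end{theorem}

Thus summable correlations suffice for any two independent multipliers, and square-summable ones for any three. The same proof gives a case of the higher-dimensional problem studied in \cite{KS} and \cite{EL}. An action of $\Z^r$ by automorphisms of $\T^d$ is \emph{totally irreducible} if no subgroup of finite index preserves a rational subspace other than $0$ and $\Q^d$.

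\begin{theorem}\label{ThTori}
Let $r\ge2$, and let $\alpha$ be a faithful, totally irreducible action of $\Z^r$ by automorphisms of $\T^d$ which contains a hyperbolic automorphism. Let $\mu$ be a continuous $\alpha$-invariant probability measure such that
\begin{equation}\label{eq:corr}
\sum_{n\in\Z^r}\Bigl|\int(\chi\circ\alpha^n)\,\overline\chi\,d\mu-\Bigl|\int\chi\,d\mu\Bigr|^2\Bigr|^{r-1}<+\infty
\end{equation}
for every character $\chi$. Then $\mu$ is the Haar measure.
\end{theorem}

\subsection*{R\'enyi dimensions}
Our last result concerns all continuous invariant measures. For $s>0$ set
\[
Z_n(s)=\sum_{i=0}^{n-1}\mu\Bigl(\Bigl[\frac in,\frac{i+1}n\Bigr)\Bigr)^s .
\]
For $0<s<1$, the \emph{upper R\'enyi dimension of order $s$} of $\mu$ is the upper limit of $\log Z_n(s)/((1-s)\log n)$. At $s=0$ this notion reduces to the box dimension of the support, and at $s=1$ to the normalized entropy. For continuous ergodic measures, positivity at $s=0$ follows from Furstenberg's theorem, while positivity at $s=1$ is equivalent to his conjecture. We obtain part of the range in between.

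\begin{theorem}\label{ThRenyi}
Let $r\ge2$, let $p_1,\dots,p_r\ge2$ be multiplicatively independent integers, and let $0<s<\frac{r-1}{r+1}$. There exists $\tau>0$ such that every $\mu\in\cP_c(\T)$ invariant under $T_{p_1},\dots,T_{p_r}$ satisfies $Z_n(s)\ge n^{\tau}$ for infinitely many $n$.
\end{theorem}

For two multipliers the range is $s<1/3$. For a semigroup with infinitely many independent elements, every order $s<1$ is covered.

\subsection*{The method}
If two points share a long block of base $p$ digits and differ just before it, their difference is very close to a rational number, whose $T_q$-orbit is well distributed. On the other hand, a measure of entropy zero gives almost full mass to a set $K$ for which $K-K$ is small. So one of the two points has an atypical stretch of $T_q$-orbit.

The use of such differences goes back to Furstenberg \cite{F}. The $p$-adic orbits of $q$ are central in \cite{Host}, and the comparison of differences with covering numbers appears in \cite{BLMV} and \cite{Ho}. The propagation of information across non-expansive directions is a theme of \cite{BL}.

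What we add is a count of how many stretches have to be tested. One typical stretch of length $N$ determines about $h(N)$ new digits, where $p^{h(N)}$ is the largest denominator for which orbits of length $N$ are known to be well distributed. If the probabilities of failure are summable along these tests, boundedly many digits determine all the others, and $\mu$ has an atom. The elementary value $h(N)\asymp\log N$ just fails for variance $O(N)$. The method of Korobov and Vinogradov gives $h(N)=(\log N)^{\beta}$ for every $\beta<3/2$, which is enough.

\subsection*{Organization of the paper}
Theorems \ref{ThVar} and \ref{ThDev} are proved in Section \ref{sec:coprime}, using an exponential sum estimate established in Section \ref{sec:sums}. Section \ref{sec:criterion} contains a criterion for a measure on a torus or a solenoid to be atomic. In Section \ref{sec:appl} we apply it to prove Theorems \ref{ThRank}, \ref{ThTori} and \ref{ThRenyi}, and we end with an example and a question.

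\section{Proof of Theorems \ref{ThVar} and \ref{ThDev}}\label{sec:coprime}

We need two inputs. The first is Rudolph's theorem \cite{R}: \emph{if $p,q\ge2$ are coprime and $\mu\in\cP(\T)$ is invariant and ergodic under the semigroup generated by $T_p$ and $T_q$, then either $\mu=\Leb$ or $h_\mu(T_p)=0$.} The second is proved in Section \ref{sec:sums}.

\begin{lemma}\label{LemK}
Let $p,q\ge2$ be coprime, $2/3<\theta<1$ and $\eps>0$. There exists $D_1$ such that
\[
\Bigl|\sum_{n=0}^{N-1}e(aq^n/D)\Bigr|\le\eps N
\]
whenever $D\ge D_1$ divides a power of $p$, $\gcd(a,D)=1$ and $\log N\ge(\log D)^\theta$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{ThDev}]
By \eqref{eq:dev}, the probabilities appearing there have lower limit $0$. Hence the $L^2$-limit of $A_Nf$ is constant for every continuous $f$, and $\mu$ is $T_q$-ergodic. Suppose that $\mu\neq\Leb$. By Rudolph's theorem $h_\mu(T_p)=0$. We will show that $\mu$ has an atom.

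\begin{claim}\label{Cl1}
There exist a continuous $f:\T\to[0,1]$ with $\int f\,d\mu<1/20$, a trigonometric polynomial $g\ge0$ with $\int g\,d\Leb<1/2$, and $\delta>0$, such that $g(z)\ge1$ whenever
\[
\|z-(x-x')\|\le\delta\quad\text{for some }x,x'\text{ with }f(x)<1\text{ and }f(x')<1 .
\]
\end{claim}

\begin{proof}
Let $H_k$ be the Shannon entropy of $\mu$ for the partition of $\T$ into the intervals $[ip^{-k},(i+1)p^{-k})$. Then $H_k=o(k)$. By Markov's inequality, the intervals of measure less than $p^{-k/3}$ have total measure at most $3H_k/(k\log p)$. Fix $k$ such that this is less than $1/20$ and $8p^{-k/3}<1/2$.

Let $K$ be the union of the closures of the other intervals, of which there are at most $p^{k/3}$. Set $\delta=p^{-k}$ and $f(x)=\min(1,\dist(x,K)/\delta)$. The points $z$ in the statement lie within $3\delta$ of $K-K$, hence in a union of at most $p^{2k/3}$ closed arcs of length $8\delta$. This union has Lebesgue measure less than $1/2$, so its indicator function has a majorant $g$ as required.
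\end{proof}

Call $x$ \emph{$N$-good} if $A_Nf(x)\le1/10$, and let $P_N$ be the measure of the set of points which are not $N$-good. By \eqref{eq:dev} with $\eps=1/20$, there exists $\beta\in(1,3/2)$ such that
\begin{equation}\label{eq:PN}
\sum_{N\ge2}P_N(\log N)^{-\beta}<+\infty .
\end{equation}
Fix $\theta$ with $2/3<\theta<1/\beta$.

\begin{claim}\label{Cl2}
There exists $D_0$ with the following property. Let $z$ be a rational number whose reduced denominator $D\ge D_0$ divides a power of $p$, and let $\log N\ge(\log D)^\theta$. If $x$ and $x'$ are $N$-good, then $\|x-x'-z\|>\delta q^{-N}$.
\end{claim}

\begin{proof}
Suppose that $\|x-x'-z\|\le\delta q^{-N}$. Then $\|q^nz-(q^nx-q^nx')\|\le\delta$ for $0\le n<N$. For at least $4N/5$ of these $n$, both $f(q^nx)$ and $f(q^nx')$ are less than $1$. So $A_Ng(z)\ge4/5$ by Claim \ref{Cl1}.

Now write $g(x)=\sum_{|m|\le M}g_me(mx)$, where $g_0<1/2$. For $0<|m|\le M$, the reduced denominator of $mz$ divides $D$ and is at least $D/M$. Lemma \ref{LemK} thus gives $A_Ng(z)<4/5$ if $D_0$ is large enough, a contradiction.
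\end{proof}

We now choose the stretches of orbit to be tested. Fix integers $k_0,\kappa\ge1$ with $2^{k_0}\ge D_0$ and $p^\kappa\ge2q^2$. For $j\ge1$, let $h_j=\lceil j^\beta\rceil$, and let $N_j$ minimize $P_N$ over $2^j\le N<2^{j+1}$. By \eqref{eq:PN}, $\sum_j2^jj^{-\beta}P_{N_j}<+\infty$. Since $\beta\theta<1$, we can fix $J$ such that
\begin{enumerate}
\item $2^{-2^j}\le\delta$ for every $j\ge J$;
\item $\bigl((k_0+h_j)\log p\bigr)^\theta\le j\log2$ for every $j\ge J$;
\item $\sum_{j\ge J}(\kappa2^j/h_j+1)\,P_{N_j}<1/2$.
\end{enumerate}
Define $\ell_0=\kappa2^J$ and $\ell_{i+1}=\ell_i+h_{j(i)}$, where $j(i)$ is the integer $j$ such that $\kappa2^j\le\ell_i<\kappa2^{j+1}$. Each $j\ge J$ equals $j(i)$ for at most $\kappa2^j/h_j+1$ indices $i$.

Fix $I\ge1$, and set
\[
G=\bigl\{x\in\T\,;\ p^{\ell_I-\ell_{i+1}}x\text{ is }N_{j(i)}\text{-good for every }0\le i<I\bigr\}.
\]
By (3) and the $T_p$-invariance of $\mu$, we have $\mu(G)>1/2$. Let $x_1,x_2,\dots$ be the base $p$ digits of $x\in[0,1)$. Put $L=k_0+\ell_I$, and for $0\le i\le I$ let
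\[
w_i(x)=(x_{L-\ell_i+1},\dots,x_L)
\]
be the block formed by the last $\ell_i$ among the first $L$ digits.

\begin{claim}\label{Cl3}
If $x,x'\in G$ and $w_0(x)=w_0(x')$, then $w_I(x)=w_I(x')$.
\end{claim}

\begin{proof}
Otherwise there exists $i<I$ with $w_i(x)=w_i(x')$ and $w_{i+1}(x)\ne w_{i+1}(x')$. Write $j=j(i)$, $h=h_j$ and $N=N_j$. The points $y=p^{\ell_I-\ell_{i+1}}x$ and $y'=p^{\ell_I-\ell_{i+1}}x'$ are $N$-good. Modulo $1$,
\[
y=\frac{a+t}{p^{k_0+h}},\qquad y'=\frac{a'+t'}{p^{k_0+h}},
\]
where $a,a'$ are integers and $t,t'\in[0,1)$. The first $\ell_i$ digits of $t$ form the block $w_i(x)$, and the last $h$ digits of $a$ are the first $h$ digits of $w_{i+1}(x)$. The same holds for $t'$, $a'$ and $x'$. Hence $|t-t'|\le p^{-\ell_i}$, and $p^h$ does not divide $a-a'$.

Let $D$ be the reduced denominator of $z=(a-a')/p^{k_0+h}$. It divides $p^{k_0+h}$ but not $p^{k_0}$. So some prime occurs in $D$ with exponent larger than $k_0$, and $D\ge2^{k_0}\ge D_0$. By (2), $(\log D)^\theta\le\log N$. Finally, by (1),
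\[
q^N\|y-y'-z\|\le q^{2^{j+1}}p^{-\kappa2^j}\le2^{-2^j}\le\delta .
\]
This contradicts Claim \ref{Cl2}.
\end{proof}

By Claim \ref{Cl3}, $w_I$ takes at most $p^{\ell_0}$ values on $G$. Now $w_I(x)$ consists of the first $\ell_I$ digits of $p^{k_0}x$. Using invariance again, we find an interval of length $p^{-\ell_I}$ whose measure is at least $p^{-\ell_0}/2$. Since $\ell_0$ does not depend on $I$ and $\ell_I\to+\infty$, the measure $\mu$ has an atom. This contradiction proves Theorem \ref{ThDev}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThVar}]
By uniform approximation, it suffices to check \eqref{eq:dev} for a real trigonometric polynomial $f$. By Minkowski's inequality, the variance of $A_Nf$ is $O((\log N)^\gamma/N)$ for some $\gamma<1/2$. Chebyshev's inequality then gives \eqref{eq:dev} for every $\beta\in(1+\gamma,3/2)$.
\end{proof}

\section{Proof of Lemma \ref{LemK}}\label{sec:sums}

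For powers of a fixed odd prime, an estimate of this strength is due to Korobov \cite{Ko}. We need composite moduli, including even ones, so we give the proof, which follows his method.

Let $J_{l,k}(P)$ be the number of integer solutions $1\le y_1,\dots,y_{2l}\le P$ of the system
\[
y_1^i+\dots+y_l^i=y_{l+1}^i+\dots+y_{2l}^i,\qquad1\le i\le k .
\]
We use Vinogradov's mean value theorem in the form \cite[Ch.~VI, Th.~1]{Ka}: \emph{for integers $k\ge2$, $t\ge1$, $l\ge kt$ and $P\ge1$,}
\begin{equation}\label{eq:VMVT}
J_{l,k}(P)\le(kt)^{6kt}(2k)^{4k(k+1)t}\;P^{\,2l-\frac{k(k+1)}2\left(1-(1-1/k)^t\right)} .
\end{equation}

\begin{proof}[Proof of Lemma \ref{LemK}]
Below, $\varpi$ runs over the prime divisors of $p$, $\omega$ is their number, and $v_\varpi$ is the $\varpi$-adic valuation. Asymptotic notation refers to $D\to+\infty$ and is uniform in $a$. Fix $\eta$ with $1-\theta<\eta<1/3$, and set
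\[
\nu_\varpi=v_\varpi(D),\qquad k=\lfloor(\log D)^\eta\rfloor,\qquad P=\lceil D^{1/k}\rceil .
\]
Then $k^3=o(\log D)$ and $D\le P^k\le D^{1+o(1)}$.

Fix $\tau_0\ge1$ with $q^{\tau_0}\equiv1\bmod p^2$. For every $t\ge1$ we have $v_\varpi(q^{\tau_0t}-1)=v_\varpi(q^{\tau_0}-1)+v_\varpi(t)$. Let
\[
\tau=\tau_0\prod_\varpi\varpi^{\lceil\nu_\varpi/k\rceil},\qquad Q=q^\tau-1 .
\]
For a constant $C_0$ depending only on $p$ and $q$,
\begin{equation}\label{eq:vQ}
\nu_\varpi/k\le v_\varpi(Q)\le\nu_\varpi/k+C_0 .
\end{equation}
Moreover $\tau P^2=O(D^{3/k})=o(N)$, because $1-\eta<\theta$. Replacing $n$ by $n+\tau xy$ changes the sum of the lemma by at most $2\tau P^2$ when $1\le x,y\le P$. We average over $x$ and $y$, and note that $aq^n$ is coprime to $D$. It is then enough to prove that
\[
W=\sum_{x,y=1}^Pe\bigl(a(1+Q)^{xy}/D\bigr)=o(P^2)
\]
uniformly over the integers $a$ coprime to $D$.

By \eqref{eq:vQ}, $D$ divides $Q^k$. So for integers $w\ge0$, modulo $1$,
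\[
\frac{a(1+Q)^w}D=\frac aD\sum_{j=0}^k\binom wjQ^j=\sum_{i=0}^k\xi_iw^i,\qquad\xi_i=\frac aD\sum_{j=i}^ks(j,i)\frac{Q^j}{j!}.
\]
Here the Stirling numbers $s(j,i)$ are integers, and $s(i,i)=1$. Let $D_i$ be the reduced denominator of $\xi_i$.

\begin{claim}\label{Cl4}
For $k/2\le i\le3k/4$, we have $D^{1/(4\omega)-o(1)}\le D_i\le k!\,P^i$.
\end{claim}

\begin{proof}
The number $k!\,\xi_i$ is an integer multiple of $Q^i/D$. By \eqref{eq:vQ}, $D_i\le k!\,D^{1-i/k}\le k!\,P^i$.

For the lower bound, choose $\varpi$ with $\varpi^{\nu_\varpi}\ge D^{1/\omega}$. For large $D$ we have $v_\varpi(Q)>\log_2k$, so $v_\varpi(Q^j/j!)$ is strictly increasing in $j\le k$. Hence
\[
v_\varpi(\xi_i)=-\nu_\varpi+v_\varpi(Q^i/i!)\le-\nu_\varpi/4+C_0k ,
\]
and $D_i\ge D^{1/(4\omega)}p^{-C_0k}$.
\end{proof}

Fix an integer $c\ge1$ with $2e^{-c}\le1/(40\omega)$. Set $l=ck^2$, $M_i=lP^i$ and $J=J_{l,k}(P)$. For $\lambda\in\Z^k$, let $J(\lambda)$ count the tuples $1\le y_1,\dots,y_{2l}\le P$ with $\sum_{t\le l}(y_t^i-y_{l+t}^i)=\lambda_i$ for all $i$. Then $J(\lambda)\le J$ and $\sum_\lambda J(\lambda)=P^{2l}$. Also $J(\lambda)=0$ outside the box $|\lambda_i|<M_i$, to which all sums over $\lambda$ are restricted below. With $S(\lambda)=\sum_{x=1}^Pe(\sum_{i=1}^k\xi_i\lambda_ix^i)$, H\"older's inequality gives
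\[
|W|^{2l}\le P^{2l-1}\sum_{x=1}^P\Bigl|\sum_{y=1}^Pe\Bigl(\sum_{i=1}^k\xi_ix^iy^i\Bigr)\Bigr|^{2l}\le P^{2l-1}\sum_\lambda J(\lambda)|S(\lambda)| .
\]
We apply H\"older's inequality once more and expand $|S(\lambda)|^{2l}$. This gives
\begin{equation}\label{eq:W}
|W|^{4l^2}\le P^{8l^2-4l}J\sum_\lambda|S(\lambda)|^{2l}\le P^{8l^2-4l}J^2\prod_{i=1}^k\Sigma_i ,
\end{equation}
where
\[
\Sigma_i=\sum_{|u|<M_i}\Bigl|\sum_{|u'|<M_i}e(\xi_iuu')\Bigr| .
\]
Trivially $\Sigma_i\le(2M_i)^2$. Summing the geometric series and splitting the range of $u$ into blocks of length $D_i$, we also get
\[
\Sigma_i\le\Bigl(\frac{2M_i}{D_i}+1\Bigr)\bigl(2M_i+D_i(1+\log D_i)\bigr).
\]
For $k/2\le i\le3k/4$ we have $M_i\ge D^{1/2}$ and $k!=D^{o(1)}$. Claim \ref{Cl4} then yields $\Sigma_i\le(2M_i)^2D^{-1/(4\omega)+o(1)}$. There are at least $k/5$ such indices when $D$ is large, so
\[
\prod_{i=1}^k\Sigma_i\le P^{k(k+1)}D^{-k/(20\omega)+o(k)} .
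\]
By \eqref{eq:VMVT} with $t=ck$,
\[
J^2\le e^{O(k^3\log k)}P^{4l-k(k+1)+2e^{-c}k^2}\le P^{4l-k(k+1)}D^{k/(40\omega)+o(k)} .
\]
Inserting both bounds in \eqref{eq:W}, we obtain $(|W|/P^2)^{4l^2}\le D^{-k/(50\omega)}$ for large $D$. Therefore
\[
\frac{|W|}{P^2}\le\exp\Bigl(-\frac{\log D}{200\,\omega c^2k^3}\Bigr),
\]
which tends to $0$.
\end{proof}

\section{A criterion for measures to be atomic}\label{sec:criterion}

\subsection{The setting}
Let $\K$ be a number field and $S$ a finite set of places containing the archimedean ones. We equip $Y=\prod_{v\in S}\K_v$ with the norm $\|y\|=\max_v|y_v|_v$, where $|\cdot|_v$ is an absolute value defining $v$. Let $\Lambda$ be a subgroup of $\K$ which is discrete and cocompact in $Y$. Let $X=Y/\Lambda$, with the quotient metric $d$.

Let $r\ge2$, and let $\gamma_1,\dots,\gamma_r\in\K^*$ be multiplicatively independent, with $\gamma_i\Lambda=\Lambda$. For $n\in\Z^r$, multiplication by $\gamma^n=\prod_i\gamma_i^{n_i}$ defines an automorphism $\alpha^n$ of $X$. The maps $\varphi_v(n)=\log|\gamma^n|_v$ extend to linear forms on the Euclidean space $\R^r$. We assume that there exists $n_0\in\Z^r$ such that
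\[
\varphi_v(n_0)\neq0\quad\text{for every }v\in S .
\]
Constants in this section may depend on these data. Fix $\delta_0\in(0,1]$ such that every non-zero element of $\Lambda$ has norm larger than $(4+\|\gamma^{n_0}\|)\delta_0$. In particular $d(y+\Lambda,0)=\|y\|$ if $\|y\|\le2\delta_0$.

We use the lower bounds for linear forms in logarithms, \cite{BW} at the archimedean places and \cite{Y} at the finite ones, in the following form: \emph{there exists $C$ such that}
\begin{equation}\label{eq:baker}
|\gamma^n-1|_v\ge(2+|n|)^{-C}\quad\text{\emph{for every }}n\in\Z^r\setminus\{0\}\text{\emph{ and every }}v\in S .
\end{equation}

\subsection{Separating two points}
If two points of $X$ are close, the times at which they remain close fill a convex polyhedron. We first check that such a polyhedron has a large face near the origin.

\begin{lemma}\label{LemFace}
There exists $\sigma\in(0,1)$ with the following property. Let $b_v\in(0,+\infty]$, $v\in S$, be not all infinite, let
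\[
\Omega=\{t\in\R^r\,;\ \varphi_v(t)\le b_v\text{ for every }v\in S\},
\]
and let $\rho$ be the distance from $0$ to $\R^r\setminus\Omega$. Then there exist $v\in S$ and $t_0\in\R^r$ with $|t_0|\le2\rho$ and $\varphi_v(t_0)=b_v$, such that every $t$ with $|t-t_0|\le\sigma\rho$ and $\varphi_v(t)\le b_v$ belongs to $\Omega$.
\end{lemma}

\begin{proof}
We may rescale the forms to have norm $1$. Among equal forms we keep only the strongest constraint, so we may suppose that they are distinct. By homogeneity we may also suppose that $\rho=\min_vb_v=1$. The families $b=(b_v)$ then range over a compact subset of $[1,+\infty]^S$.

Fix $b$. The rays from $0$ which leave $\Omega$ at distance less than $2$ form a non-empty open set of directions. A ray which leaves $\Omega$ through two of the bounding hyperplanes lies in the kernel of one of the non-zero forms $b_{v'}\varphi_v-b_v\varphi_{v'}$. So there exist $v$ and $t_0$ with $|t_0|<2$, $\varphi_v(t_0)=b_v$, and $\varphi_{v'}(t_0)<b_{v'}$ for $v'\ne v$. The strict inequalities persist near $t_0$. They also persist if $b$ is replaced by a nearby $b'$ and $t_0$ by $(b'_v/b_v)t_0$. Thus one value of $\sigma$ works in a neighborhood of $b$, and we conclude by compactness.
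\end{proof}

\begin{proposition}\label{PropSep}
There exist constants $A,c_1,C_1>0$ and, for all large $j$, families $\cF_j$ of finite subsets of $\Z^r$, such that:
\begin{enumerate}
\item[(a)] $|\cF_j|\le C_12^j/j$, and each $F\in\cF_j$ has at least $c_12^{j(r-1)}$ elements, pairwise incongruent modulo $\Z n_0$;
\item[(b)] for every $J$ there exists $\eta>0$ such that, if $0<d(x,x')<\eta$, there exist $j\ge J$ and $F\in\cF_j$ for which the points $\alpha^n(x-x')$, $n\in F$, are at mutual distances larger than $2e^{-Aj}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $u_v$ be the unit vector with $\varphi_v(u_v)=|\varphi_v|$. Set $w_v=|\varphi_v(n_0)|$ and $R_j=\sigma2^j/3$. For each $v$ and $j$, choose an $R_j$-dense subset of the ball of radius $2^{j+2}$ in $\ker\varphi_v$, of cardinality bounded independently of $j$. For $a$ in this subset and $b\in j\Z$ with $|b|\le2^{j+3}$, put $s=a+bu_v$ and
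\[
F=\{n\in\Z^r\,;\ |n-s|\le R_j\ \text{ and }\ 0\le\varphi_v(n-s)<w_v\}.
\]
Let $\cF_j$ consist of all these sets, as $v$, $a$ and $b$ vary. Then $|\cF_j|=O(2^j/j)$.

Each coset of $\Z n_0$ has exactly one element $n$ with $0\le\varphi_v(n-s)<w_v$. If $\eps>0$ is a small constant and $j$ is large, this element belongs to $F$ whenever the coset meets the ball of center $s$ and radius $\eps R_j$. That ball contains $\gg2^{jr}$ integer points, and $O(2^j)$ in each coset. This proves (a).

To prove (b), we may suppose that $J$ is large. Let $y\ne0$ be a lift of $x-x'$ with $\|y\|<\eta$. Apply Lemma \ref{LemFace} with $b_v=\log(\delta_0/|y_v|_v)$, so that
\[
\Omega\cap\Z^r=\{n\in\Z^r\,;\ \|\gamma^ny\|\le\delta_0\}.
\]
If $\eta$ is small enough, then $2^j\le\rho<2^{j+1}$ for some $j\ge J$. Let $v$ and $t_0$ be given by the lemma, and write $t_0=a^*+b^*u_v$ with $a^*\in\ker\varphi_v$. Take the set $F\in\cF_j$ associated with $v$, with a point $a$ such that $|a-a^*|\le R_j$, and with the $b\in j\Z$ such that $b^*-2j<b\le b^*-j$. For $n\in F$,
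\[
|n-t_0|\le2R_j+2j\le\sigma\rho\qquad\text{and}\qquad-2j|\varphi_v|\le\varphi_v(n)-b_v\le w_v-j|\varphi_v|\le0 .
\]
Hence $n\in\Omega$, so that $\|\gamma^ny\|\le\delta_0$, while $|\gamma^ny_v|_v\ge\delta_0e^{-2j|\varphi_v|}$.

For distinct $n,n'\in F$, the vector $(\gamma^n-\gamma^{n'})y$ has norm at most $2\delta_0$. By \eqref{eq:baker},
\begin{align*}
d\bigl(\alpha^n(x-x'),\alpha^{n'}(x-x')\bigr)&=\|(\gamma^n-\gamma^{n'})y\|\ge|\gamma^{n-n'}-1|_v\,|\gamma^{n'}y_v|_v\\
&\ge(2+2^j)^{-C}\delta_0e^{-2j|\varphi_v|}.
\end{align*}
This exceeds $2e^{-Aj}$ for a suitable constant $A$.
\end{proof}

No invariance is needed in the following consequence.

\begin{corollary}\label{CorAtom}
Let $\mu$ be a Borel probability measure on $X$. For large $j$, let $E_j\subseteq X$ be a Borel set which can be covered by $o(2^{j(r-1)/2})$ sets of diameter at most $e^{-Aj}$. For $F\in\cF_j$, let $B_j(F)$ be the set of points $x$ such that $\alpha^nx\notin E_j$ for more than $|F|/4$ elements $n$ of $F$. If
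\begin{equation}\label{eq:BC}
\sum_j\sum_{F\in\cF_j}\mu(B_j(F))<+\infty ,
\end{equation}
then $\mu$ is purely atomic.
\end{corollary}

\begin{proof}
Let $G_J$ be the set of points lying in no $B_j(F)$ with $j\ge J$. By the Borel--Cantelli lemma, $\bigcup_JG_J$ has full measure. It suffices to show that $G_J$ is finite for large $J$.

Let $x,x'\in G_J$, $j\ge J$ and $F\in\cF_j$. Both $\alpha^nx$ and $\alpha^nx'$ lie in $E_j$ for at least $|F|/2$ elements $n\in F$. The number of pairs of sets in the cover of $E_j$ is $o(2^{j(r-1)})$, hence less than $|F|/2$ if $J$ is large. So there exist distinct $n,n'\in F$ with
\[
d(\alpha^nx,\alpha^{n'}x)\le e^{-Aj}\quad\text{and}\quad d(\alpha^nx',\alpha^{n'}x')\le e^{-Aj} .
\]
Then $\alpha^n(x-x')$ and $\alpha^{n'}(x-x')$ are at distance at most $2e^{-Aj}$. As this holds for all $j\ge J$ and $F\in\cF_j$, Proposition \ref{PropSep}(b) shows that $x=x'$ or $d(x,x')\ge\eta$. Since $X$ is compact, $G_J$ is finite.
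\end{proof}

\section{Applications}\label{sec:appl}

\subsection{Proof of Theorems \ref{ThRank} and \ref{ThTori}}
We first treat entropy zero in the setting of Section \ref{sec:criterion}.

\begin{proposition}\label{PropZero}
Let $\mu$ be an $\alpha$-invariant probability measure on $X$ which satisfies \eqref{eq:corr} for every character $\chi$ of $X$. Then $\mu$ is ergodic. If moreover $h_\mu(\alpha^{n_0})=0$, then $\mu$ is purely atomic.
\end{proposition}

\begin{proof}
Let $f$ be a finite linear combination of characters. For a single character, expanding the square and applying H\"older's inequality to \eqref{eq:corr} gives the bound below. By Minkowski's inequality it extends to $f$: for every finite $H\subset\Z^r$,
\begin{equation}\label{eq:varH}
\int_X\Bigl|\frac1{|H|}\sum_{n\in H}f\circ\alpha^n-\int_Xf\,d\mu\Bigr|^2d\mu\le C_f\,|H|^{-1/(r-1)} .
\end{equation}
Taking large cubes for $H$ shows that $\mu$ is ergodic.

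Set $T=\alpha^{n_0}$ and $\kappa=\min_v|\varphi_v(n_0)|$, and suppose that $h_\mu(T)=0$. Let $\cQ$ be a finite Borel partition of $X$ into sets of diameter at most $\delta_0$ with $\mu$-null boundaries. Suppose that $x$ and $x'$ lie in the same atom of $\cQ_h=\bigvee_{|i|\le h}T^{-i}\cQ$. For $|i|\le h$, let $y^{(i)}$ be the lift of $T^i(x-x')$ of norm at most $\delta_0$. The choice of $\delta_0$ forces $y^{(i+1)}=\gamma^{n_0}y^{(i)}$, and so $\|y^{(0)}\|\le e^{-\kappa h}$. From now on we take $h=\lceil Aj/\kappa\rceil$, so that the atoms of $\cQ_h$ have diameter at most $e^{-Aj}$.

Fix $\eps>0$ so small that, for all large $j$,
\begin{equation}\label{eq:eps}
\exp\bigl(\eps(1+\log|\cQ|)(2h+1)\bigr)\le2^{j/4} .
\end{equation}
As in Claim \ref{Cl1}, zero entropy provides an integer $k$ and a union $K$ of at most $e^{\eps k}/2$ atoms of $\bigvee_{0\le i<k}T^{-i}\cQ$ such that $\mu(K)>1-\eps/8$. The boundary of $K$ is $\mu$-null. So there is a real linear combination $f$ of real and imaginary parts of characters with $f\ge\mathbf 1_{X\setminus K}$ and $\int f\,d\mu<\eps/8$. Let
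\[
E_j=\bigl\{x\in X\,;\ T^ix\notin K\text{ for at most }\eps(2h+1)\text{ integers }i\in[-h,h]\bigr\}.
\]

\begin{claim}
The set $E_j$ meets $O(2^{j/4})$ atoms of $\cQ_h$.
\end{claim}

\begin{proof}
Let $x\in E_j$, and call $i\in[-h,h]$ exceptional if $T^ix\notin K$. Some residue class modulo $k$ contains at most $\eps(2h+1)/k$ exceptional integers. The elements of this class cut $[-h,h]$ into an initial piece of length less than $k$ and at most $B=(2h+1)/k+1$ blocks of length at most $k$. On a block starting at a non-exceptional integer, the $\cQ$-name of $x$ is one of at most $e^{\eps k}/2$ words.

We choose the residue class, the name on the initial piece, the set of exceptional blocks, and the names on all the blocks. The number of choices is at most
\[
k\,|\cQ|^k\cdot2^B\cdot(e^{\eps k}/2)^B\cdot|\cQ|^{\eps(2h+1)} ,
\]
which is $O(2^{j/4})$ by \eqref{eq:eps}.
\end{proof}

It remains to check \eqref{eq:BC}. For $F\in\cF_j$, let $H=\{n+in_0\,;\,n\in F,\ |i|\le h\}$. By Proposition \ref{PropSep}(a),
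\[
|H|=(2h+1)|F|\gg j\,2^{j(r-1)} .
\]
If $x\in B_j(F)$, the average of $f(\alpha^nx)$ over $n\in H$ exceeds $\eps/4$, and hence exceeds $\int f\,d\mu+\eps/8$. By \eqref{eq:varH} and Chebyshev's inequality, $\mu(B_j(F))=O(2^{-j}j^{-1/(r-1)})$. Since $|\cF_j|=O(2^j/j)$, the series \eqref{eq:BC} is dominated by a multiple of $\sum_jj^{-1-1/(r-1)}$. Corollary \ref{CorAtom} now applies.
\end{proof}

Positive entropy is handled by the theorem of Einsiedler and Lindenstrauss \cite[Th.~1.1]{EL}, which extends those of Rudolph and Johnson: \emph{let $\alpha$ be a totally irreducible, not virtually cyclic action of $\Z^r$ by automorphisms of a torus or a solenoid, and let $\mu$ be $\alpha$-invariant and ergodic; then either $\mu$ is the Haar measure or $h_\mu(\alpha^n)=0$ for every $n$.} For a solenoid, total irreducibility means that no subgroup of finite index preserves a proper infinite closed subgroup.

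\begin{proof}[Proof of Theorem \ref{ThTori}]
By irreducibility, the matrices of the action generate a number field $\K$, over which $\Q^d$ has dimension one. This identifies $\T^d$ with a space $X$ as in Section \ref{sec:criterion}, where $S$ is the set of archimedean places. The $\gamma_i$ are multiplicatively independent because the action is faithful, and the hyperbolic element provides $n_0$. By Proposition \ref{PropZero}, $\mu$ is ergodic and $h_\mu(\alpha^{n_0})>0$. So $\mu$ is the Haar measure.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThRank}]
Let $M=p_1\cdots p_r$. Take $\K=\Q$, let $S$ consist of $\infty$ and the primes $\varpi$ dividing $M$, and set $\Lambda=\Z[1/M]$, $\gamma_i=p_i$ and $n_0=(1,\dots,1)$. Then
\[
X=\Bigl(\R\times\prod_{\varpi\mid M}\Z_\varpi\Bigr)\Big/\Z ,
\]
and the first coordinate defines a map $\pr:X\to\T$ which identifies $X$ with the inverse limit of $(\T,T_M)$. The action is totally irreducible, since every subgroup of finite index of $\langle p_1,\dots,p_r\rangle$ generates the ring $\Z[1/M]$.

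The measure $\mu$ has a unique $\alpha$-invariant lift $\widetilde\mu$ to $X$, and $\widetilde\mu$ is continuous. Every character of $X$ has the form $x\mapsto e(m\pr(\alpha^{-kn_0}x))$. By invariance, its correlation at time $n$ is $\mc(m(p^{n^+}-p^{n^-}))-|\mc(m)|^2$. So $\widetilde\mu$ satisfies \eqref{eq:corr}. As in the previous proof, $\widetilde\mu$ is the Haar measure, and $\mu=\Leb$.
\end{proof}

\begin{remark}
Condition \eqref{eq:corr} was used only through \eqref{eq:varH}. For $r=2$, this inequality holds as soon as the spectral measure of each centered character has a bounded density on $\T^2$.
\end{remark}

\subsection{Proof of Theorem \ref{ThRenyi}}

\begin{proof}[Proof of Theorem \ref{ThRenyi}]
We keep the solenoid $X$ and the lift $\widetilde\mu$ of the previous proof. Let $h=\lceil2Aj\rceil$ and $n_j=M^{2h}$. If $I\subset\T$ is an interval of length $1/n_j$, the difference of two points of $\pr^{-1}(I)$ has a lift $y$ with $|y_\infty|\le M^{-2h}$ and $|y_\varpi|_\varpi\le1$ for all $\varpi$. Hence the set $X_I=\alpha^{hn_0}(\pr^{-1}(I))$ has diameter at most $2^{-h}\le e^{-Aj}$. Moreover $\widetilde\mu(X_I)=\mu(I)$. The sets $X_I$ with $I=[i/n_j,(i+1)/n_j)$ form a partition of $X$.

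The assumption on $s$ means that $s/(1-s)<(r-1)/2$. Fix $\eta>0$ such that
\[
\frac\eta2+\frac{(1+\eta)s}{1-s}<\frac{r-1}2 .
\]
Suppose that $Z_{n_j}(s)\le2^{\eta j/2}$ for all large $j$. Put $\theta_j=2^{-j(1+\eta)/(1-s)}$, and let $E_j$ be the union of the sets $X_I$ with $\mu(I)\ge\theta_j$. Their number is at most $Z_{n_j}(s)\theta_j^{-s}=o(2^{j(r-1)/2})$. Also
\[
\widetilde\mu(X\setminus E_j)\le Z_{n_j}(s)\,\theta_j^{1-s}\le2^{-j(1+\eta/2)} .
\]
By invariance and Markov's inequality, $\widetilde\mu(B_j(F))\le4\cdot2^{-j(1+\eta/2)}$ for every $F\in\cF_j$. So \eqref{eq:BC} holds and $\widetilde\mu$ is purely atomic, which is false.

Therefore $Z_{n_j}(s)>2^{\eta j/2}$ for infinitely many $j$. Since $\log n_j=O(j)$, and neither $A$ nor $\eta$ depends on $\mu$, the theorem follows.
\end{proof}

\subsection{An example and a question}
The following example shows that condition \eqref{eq:dev} is independent of the hypotheses of the theorems of Furstenberg and Rudolph.

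\begin{example}\label{ex}
For every $q\ge2$ there is a $T_q$-invariant measure $\mu\in\cP_c(\T)$ with zero entropy and full support which satisfies \eqref{eq:dev}.
\end{example}

\begin{proof}
Choose distinct primes $L_j\ge2^j$, $j\ge1$, and set $z_j=j/(q^{L_j}-1)$. Then $\sum_{0\le t<L_j}\|q^tz_j\|\le j$. Let $t_j$ be independent and uniformly distributed on $\Z/L_j\Z$. The series $x=\sum_jq^{t_j}z_j$ converges almost surely. Let $\mu$ be its law.

The system $(\T,\mu,T_q)$ is a factor of an ergodic rotation of $\prod_j\Z/L_j\Z$, so it is ergodic and has entropy zero. The support of $\mu$ contains all the points $q^tz_j+\sum_{i\ne j}z_i$. These are dense, since $q^{L_j-k}z_j-jq^{-k}\to0$ as $j\to+\infty$ for each fixed $k$. Being ergodic with infinite support, $\mu$ is continuous.

It suffices to check \eqref{eq:dev} for Lipschitz functions $f$. Let $x^{(J)}$ be the sum of the first $J$ terms of the series. It is uniformly distributed on one periodic orbit. So $A_Nf(x^{(J)})$ converges uniformly to a constant, which is close to $\int f\,d\mu$ if $J$ is large. Moreover,
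\[
\frac1N\sum_{n=0}^{N-1}\|q^n(x-x^{(J)})\|\le\sum_{J<j\le N^{1/3}}\Bigl(\frac j{L_j}+\frac jN\Bigr)+R_N ,
\]
where $R_N\ge0$ has expectation at most $\sum_{j>N^{1/3}}j2^{-j}$. The first sum is small if $J$ and $N$ are large. By Markov's inequality, the probabilities in \eqref{eq:dev} decay faster than any power of $N$.
\end{proof}

The exponent $1/2$ in Theorem \ref{ThVar} comes only from the range of Lemma \ref{LemK}. If that lemma were known for $N\ge(\log D)^{1+\eps}$ and every $\eps>0$, the proof in Section \ref{sec:coprime} would apply to any polynomial rate of mixing. Such an estimate is far beyond what is known, which suggests looking for another route.

\begin{question}
Let $p,q\ge2$ be coprime, and let $\mu\in\cP_c(\T)$ be $T_p$- and $T_q$-invariant. Suppose that for some $\eps>0$ we have $c_m(n)=O(n^{-\eps})$ for every $m\in\Z$. Is $\mu$ equal to $\Leb$?
\end{question}

\end{document}
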